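\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tk}{{\tilde\kappa}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\DeclareMathOperator{\Cp}{cap}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The inverse problem for almost periodic Schr\"odinger operators]{The inverse spectral problem for Schr\"odinger operators with smooth almost periodic potentials}
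\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all closed sets which are spectra of Schr\"odinger operators on the line with smooth Bohr almost periodic potentials. Each of them is also the spectrum of a smooth limit-periodic operator with a complete set of exponentially localized eigenfunctions.
\end{abstract}

\maketitle

\section{Introduction}

The inverse spectral theory of the operators
\[
L_p=-\frac{d^2}{dx^2}+p(x),\qquad \operatorname{dom}(L_p)=H^2(\R),
\]
with real non-decaying potentials begins with the question of which sets occur as spectra. For periodic potentials it was answered by Marchenko and Ostrovskii \cite{MO}. Every finite-gap set is the spectrum of a quasi-periodic potential (see \cite{BBEIM}, \cite{GH}). Levitan \cite{L} constructed almost periodic potentials for sets with infinitely many short and well separated gaps, and these are the backgrounds for which Grunert \cite{G} obtained transformation operators. Larger classes of sets were treated by Pastur and Tkachenko \cite{PT}, Craig \cite{C2}, Sodin and Yuditskii \cite{SY}, and Gesztesy and Yuditskii \cite{GY}. In all these works the set has positive Lebesgue measure and the operator is reflectionless on it.

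Almost periodic spectra can be much thinner. Damanik, Fillman, and Luki\'c \cite{DFL} showed that zero measure is generic for limit-periodic potentials, but their method does not prescribe the spectrum. For discrete operators Craig \cite{C1} and P\"oschel \cite{Po} prescribed eigenvalues subject to small divisor conditions, and P\"oschel realized an interval and a Cantor set in this way (see also \cite{DF}). Kotani \cite{Ko} studied the inverse problem for stationary random potentials. Necessary conditions of a potential theoretic nature are due to Johnson and Moser \cite{JM} and to Eichinger and Luki\'c \cite{EL}.

In this paper we solve the problem for almost periodic potentials in $C_b^\infty$, the space of real functions all of whose derivatives are bounded. The answer is expressed by the logarithmic capacity.

\begin{hypothesis}\label{Hyp}
The set $S\subset\R$ is closed, and
\begin{enumerate}[\rm(i)]
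\item $S$ is bounded from below,
\item $\Cp(S\cap I)>0$ for every bounded open interval $I$ which meets $S$,
\item $\liminf_{E\to+\infty}E^k\Cp\big(S\cap[E-E^{-k},E+E^{-k}]\big)>0$ for every $k\in\N$.
\end{enumerate}
\end{hypothesis}

A potential is limit-periodic if it is a uniform limit of continuous periodic functions. Its hull is the uniform closure of its translates. We call $L_p$ \emph{uniformly localized} if it has an orthonormal basis of eigenfunctions $\psi_i$, with eigenvalues $E_i$ and centers $y_i\in\R$, such that for every $A\in\R$ there are $C_A,c_A>0$ with
\[
\int_{|x-y_i|>\ell}\psi_i(x)^2dx\le C_A\E^{-c_A\ell},\qquad \ell>0,\quad E_i<A.
\]
Our main result is the following.

\begin{theorem}\label{main}
For a set $S\subset\R$ the following are equivalent.
\begin{enumerate}[\rm(a)]
\item $S=\sigma(L_p)$ for some Bohr almost periodic $p\in C_b^\infty$.
\item $S$ satisfies Hypothesis~\ref{Hyp}.
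\item There is a limit-periodic $p\in C_b^\infty$ such that, for every $q$ in the hull of $p$, the operator $L_q$ has spectrum $S$ and is uniformly localized.
\end{enumerate}
\end{theorem}

Condition (iii) plays the part which the rapid decay of the gap lengths plays in the periodic case. Nothing is required of the Lebesgue measure of $S$, or of the number and position of its gaps. In place of (iii) the construction uses only that, for every $k$,
\beq\label{weak}
\Cp\big(S\cap[E-E^{-k},E+E^{-k}]\big)\ge\E^{-E}\qquad\text{for all large }E.
\eeq
For instance, $S$ may be the union of a half-line and any compact set with property (ii). It may also be the null set obtained by covering each interval $[n,n+1]$, $n\ge0$, with $2^n$ rescaled middle-thirds Cantor sets. If \eqref{weak} holds for one $k\ge C(m+1)$, with an absolute constant $C$, the proof gives a potential with $m$ bounded derivatives. We do not determine the exact condition for potentials of finite smoothness.

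The implication from (a) to (c) shows that no condition on the spectrum alone can force an almost periodic operator to have any continuous spectrum.

\begin{corollary}
Every almost periodic potential in $C_b^\infty$ has the same spectrum as a uniformly localized limit-periodic one. In particular, every neighborhood of $0$ in $C_b^\infty$ contains a limit-periodic potential with pure point spectrum equal to $[0,\infty)$.
\end{corollary}

The second claim follows from the scaling $p(x)\mapsto\varepsilon^2p(\varepsilon x)$. Thus the theorems of Borg \cite{Bo} and Hochstadt \cite{Ho}, which identify periodic potentials with no gap or one gap, fail for almost periodic potentials. Limit-periodic operators on the line with pure point spectrum, but without a prescribed spectrum, go back to Molchanov and Chulaevskii \cite{MC}.

We obtain $p$ as a limit of potentials made of infinitely many solitons on a constant background $R$, with $R\to\infty$. To pass from $R$ to a larger value $\tilde R$, we replace the continuous spectrum in $[R,\tilde R]$ by solitons with energies in $S$. They imitate a finite-gap potential with many exponentially narrow bands. For suitable phases the theta function of these bands is almost constant in all the directions that matter, so the potential hardly changes.

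Several ingredients are borrowed. Limits of multisoliton potentials were studied in \cite{Lu}, \cite{M}, and \cite{GKZ}. Reading the soliton determinant as a sum of Boltzmann weights goes back to Lax and Levermore \cite{LL}. Narrow bands as a model of a soliton gas appear in Venakides \cite{V} and El \cite{El}. The digit sequence of Section~\ref{sec:gas} is essentially P\"oschel's \cite{Po}.

Section~\ref{sec:nec} proves (a)$\Rightarrow$(b), and Sections~\ref{sec:gas}--\ref{sec:step} prove (b)$\Rightarrow$(c). The implication (c)$\Rightarrow$(a) is trivial. For potential theory we refer to \cite{Ra}.

\section{Necessity of the hypothesis}\label{sec:nec}

Let $p$ be almost periodic, $S=\sigma(L_p)$, and $E_0=\min S$. We recall from \cite{JM}, \cite{AS}, and \cite{CS} that the Lyapunov exponent $\gamma(z)$ is nonnegative and subharmonic on $\C$. Its Riesz measure is the density of states, whose support is $S$, and $\gamma(z)/\sqrt{-z}\to1$ as $z\to-\infty$.

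\begin{lemma}\label{lem:nec}
If $p\in C_b^\infty$, then $S$ satisfies Hypothesis~\ref{Hyp}.
\end{lemma}

\begin{proof}
Part (i) is clear. Since $\gamma\ge0$, the restriction of the Riesz measure to a bounded interval has finite logarithmic energy. This gives (ii).

The function $\gamma$ is positive and harmonic in the half-plane $\Re\sqrt{E_0-z}>0$, so Herglotz's theorem gives $\gamma(z)\ge\Re\sqrt{E_0-z}$. For an upper bound let $z=\xi^2$ with $|\Im\xi|\le1$, and fix $m$. Solving $\omega^2=\xi^2-p+\omega^{1/2}(\omega^{-1/2})''$ term by term yields $\omega=\xi+\sum_{n=1}^m\omega_n(x)\xi^{1-2n}$, with real $\omega_n\in C_b^\infty$, such that the functions $\omega^{-1/2}\exp(\pm\I\int\omega)$ solve the Schr\"odinger equation with a potential $p+O(|\xi|^{-2m})$. For large $|\xi|$ we have $|\Im\omega|\le2|\Im\xi|$. Variation of constants and Gronwall's inequality give $\gamma(z)\le2|\Im\xi|+O(|\xi|^{-2m})$.

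Let $\ell=E^{-k}$ and $f(\zeta)=E^{1/2}\ell^{-1}\gamma(E+\ell\zeta)$. Taking $m>k+1$, we find
\[
\tfrac13|\Im\zeta|\le f(\zeta)\le2|\Im\zeta|+o(1),\qquad|\zeta|\le1,\quad E\to\infty.
\]
The means of $f$ over the circles of radii $1/2$ and $1/20$ therefore differ by at least $1/25$. By Jensen's formula the Riesz measure of $f$ has mass at least $1/(25\log10)$ on $[-1/2,1/2]$. Its Green potential in the unit disc is at most $3$, since $0\le f\le3$. Hence its support in $[-1/2,1/2]$ has capacity bounded below by an absolute constant, which is (iii).
\end{proof}

\section{Soliton gases}\label{sec:gas}

From now on $S$ satisfies (i), (ii), and \eqref{weak}, and $\min S=0$. To a power of two $P$ we attach the numbers
\beq\label{scales}
Q=P^a,\quad T=Q^a,\quad\tilde P=T^a,\quad\tilde Q=\tilde P^a,\quad\delta=\tilde Q^{-a},\quad\tilde\delta=\delta^{a^3}.
\eeq
So $\tilde Q,\tilde\delta$ belong to $\tilde P$ as $Q,\delta$ belong to $P$. All constants $C,c$ and all exponents $O(1)$ are absolute. The integer $a$ is fixed and large compared with them, and $P$ is large compared with $a$. Thus any absolute power of one of $P,Q,T,\tilde P,\tilde Q,1/\delta$ is negligible against the next, and $\log(1/\tilde\delta)=o(P)$.

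For $2\le R\le P$ put
\[
\kappa(z)=\Re\sqrt{R-z},\qquad g(z,t)=\log\Big|\frac{\sqrt{R-z}+\sqrt{R-t}}{\sqrt{R-z}-\sqrt{R-t}}\Big|,\qquad U^\nu=\int g(\cdot,t)d\nu(t).
\]
Here $g$ is the Green function of $\C\setminus[R,\infty)$. For $E,t\in[0,R)$, let $r\le1$ be the ratio of $\kappa(E)$ and $\kappa(t)$. Then
\beq\label{gest}
2r\le g(E,t)\le\log\frac{4P}{|E-t|},\qquad g(E,t)\le3r\quad\text{if }r\le\tfrac12 .
\eeq

We call a finite measure $\nu$ \emph{dyadic} if it has no atoms and $\nu((-\infty,E])$ is a dyadic rational for all $E\notin\supp\nu$.

\begin{lemma}\label{lem:nu}
Let $J\subset[0,P]$ be a closed interval with $\Cp(S\cap J)\ge\E^{-P}$. There is a dyadic probability measure $\nu_J$, whose support is the closure of $S\cap\operatorname{int}J$, such that
\beq\label{nu}
\int\log\frac{4P}{|E-t|}d\nu_J(t)\le3P,\qquad0\le E\le P.
\eeq
Its distribution function can also be made dyadic at finitely many given points.
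\end{lemma}

\begin{proof}
By Frostman's theorem, the integral in \eqref{nu} for the equilibrium measure of $S\cap J$ is at most $P+\log4P$. By (ii), every rational open subinterval of $J$ which meets $S$ carries a measure on $S$ with bounded potential. Adding small multiples of these and normalizing, we get the right support and increase the bound by at most $1$.

Now list the given points and one point from each gap of the support. The $k$-th point divides an interval between earlier points (or endpoints of $J$) into two parts. If both have positive mass, multiply the measure on them by factors within $2^{-k-3}$ of $1$, keeping their total mass, so that the distribution function becomes dyadic at this point. Otherwise it is dyadic there already. The limiting measure has density between $1/2$ and $2$ with respect to the original one.
\end{proof}

Let $y=\sum_{k\ge0}y^{(k)}2^k$ be the $2$-adic expansion of $y\in\Z$. Let $u(y)\in(0,1)$ be the number whose binary digit of weight $2^{-k-1}$ is $y^{(k)}$ for even $k$ and $1-y^{(k)}$ for odd $k$. It is never a dyadic rational. For $i=(y,l)\in\Z\times\N_0$ we write $y_i=y$ and $u_i=l+u(y)$. A function of $i$ is called limit-periodic if it is uniformly continuous in $y$ for the $2$-adic metric.

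Let $N$ be a dyadic measure with compact support in $[0,R)$. The indices with $u_i<N(\R)$ are called \emph{solitons}. The soliton $i$ has the position $y_i$ and the energy $E_i$ defined by $N([0,E_i])=u_i$. The energies are dense in $\supp N$. They are limit-periodic, because the inverse distribution function of $N$ jumps only at dyadic rationals. We abbreviate $\kappa_i=\kappa(E_i)$ and $g_{ij}=g(E_i,E_j)$.

\begin{lemma}\label{lem:points}
For $i\ne j$ we have
\beq\label{sep}
|u_i-u_j|\ge\min\{1,(16|y_i-y_j|)^{-1}\}.
\eeq
If $J$ is an interval containing $E_i$, then
\beq\label{LS}
\sum_{j\ne i,\ E_j\in J,\ |y_j-y_i|\le\ell}g_{ij}\le C(1+\ell)\int_Jg(E_i,t)dN(t).
\eeq
For every interval $I$ and every function $f$ of bounded variation,
\beq\label{disc}
\Big|\sum_{y_i\in I}f(E_i)-|I|\int fdN\Big|\le C(1+N(\R))(\sup|f|+\operatorname{Var}f)\log(2+|I|).
\eeq
\end{lemma}

\begin{proof}
Let $y\ne y'$ and $\dist(u(y)-u(y'),\Z)<2^{-s}$. We claim that $|y-y'|\ge2^{s-3}$, which gives \eqref{sep}. If the first $s$ digits of $u(y)$ and $u(y')$ agree, then $2^s$ divides $y-y'$. Otherwise they form cyclically consecutive numbers. So for some $m\ge-1$ they agree for $k<m$, and for $m<k<s$ they are all $1$ for one number and all $0$ for the other. If $m\ge s-3$, the claim is clear. If $m<s-3$, then modulo $2^s$ the difference $y-y'$ is within $2^m$ of $\pm\sum_{m<k<s}(-2)^k$, hence within $2^{s-3}$ of $\pm2^s/3$. The claim follows.

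By \eqref{sep}, the numbers $u_j$ occurring in \eqref{LS}, together with $u_i$, are $c/(1+\ell)$-separated. Since $g(E_i,t)$ decreases as $t$ moves away from $E_i$, comparison of the sum with the integral gives \eqref{LS}.

On $2^s$ consecutive integers, $u(y)$ visits each dyadic interval of length $2^{-s}$ once. Splitting $I\cap\Z$ into $O(\log(2+|I|))$ such blocks gives \eqref{disc}.
\end{proof}

A \emph{gas} consists of $R$, $N$, and limit-periodic real numbers $b_i$. Fix $x\in\R$ and let $\epsilon_i=1$ if $y_i\le x$ and $\epsilon_i=-1$ otherwise. A \emph{configuration} at $x$ is a finitely supported family $n=(n_i)$ with $n_i\in\{0,\epsilon_i\}$. Define
\begin{align}
h_i(x)&=b_i+\kappa_i(x-y_i)-\sum_{j\ne i}g_{ij}\big(1_{y_j\le x}-1_{y_j\le y_i}\big),\label{h}\\
H(n)&=\sum_in_ih_i(x)+\sum_{\{i,j\}}n_in_jg_{ij},\qquad Z_x(t)=\sum_n\E^{-2H(n)-2t\kappa\cdot n},\label{H}
\end{align}
where $\{i,j\}$ runs over unordered pairs of distinct solitons and $\kappa\cdot n=\sum\kappa_in_i$. We write $\mathbb P_x$ and $\mathbb E_x$ for probability and expectation with the weights $\E^{-2H(n)}/Z_x(0)$. Configurations are measured by
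\[
\#n=\sum|n_i|,\qquad\|n\|=\sum|n_i|(1+|x-y_i|),\qquad\|n\|_\kappa=\sum\kappa_i|n_i|(1+|x-y_i|).
\]
Suppose the numbers $\kappa_i$ and $g_{ij}$ in \eqref{h} and \eqref{H} are changed by $\Delta\kappa_i$ and $\Delta g_{ij}$. Assigning each pair to its member farther from $x$, we see that
\beq\label{pert}
|\Delta\kappa_i|\le\varepsilon,\quad\sum_{j\ne i,\,|y_j-y_i|\le\ell}|\Delta g_{ij}|\le\varepsilon(1+\ell)\ \text{ for all }i,\ell\quad\Longrightarrow\quad|\Delta H(n)|\le C\varepsilon\|n\|.
\eeq

We call the gas \emph{$(R,P)$-admissible} if the following hold.
\begin{enumerate}[({A}1)]
\item $\supp N$ is the closure of $S\cap[0,R-Q^{-2})$, and $N(\R)\in\delta^3\Z$.
\item $U^N(E)\le(1-1/P)\kappa(E)$ for $E<R$.
\item $\int_{R-1/P}^R\log\frac{4P}{|E-t|}dN(t)\le\delta^2$ for $0\le E\le P$.
\item $H(n)\ge\|n\|_\kappa/P-P$ for all $x$ and $n$.
\end{enumerate}
By the domination principle it suffices to check (A2) on $\supp N$. Letting $E\uparrow R$ in (A2) gives
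\beq\label{mass}
\int\frac{2}{\kappa(t)}dN(t)\le1-\frac1P,\qquad\text{hence}\quad N(\R)\le\tfrac12\sqrt P .
\eeq
Solitons with $E_i>R-1/P$ are called \emph{edge solitons}. They have $\kappa_i\ge1/Q$, and by (A3) and \eqref{sep} they are at least $\delta^{-2}/16$ apart. The other solitons have $\kappa_i\ge P^{-1/2}$, and at most $P$ of them share a position. Therefore
\beq\label{count}
(\#n)^2\le P^{O(1)}(1+\|n\|_\kappa),\qquad\sum_n\E^{-\|n\|_\kappa/(4P)}\le\exp(P^{O(1)}).
\eeq
Together with (A4) this shows that
\beq\label{tilt}
H(n)+t\kappa\cdot n\ge\|n\|_\kappa/(2P)-P^{O(1)},\qquad|t|\le1 .
\eeq

The next two lemmas will be used repeatedly.

\begin{lemma}\label{lem:comp}
Let $\cH_1,\cH_2$, and $|\cdot|\ge0$ be functions on a countable set, and let $\lambda,\Lambda>0$. Suppose that $\cH_k(n)\ge\lambda|n|-\Lambda$, that $\cH_k(n_0)\le\Lambda$ for some $n_0$ and $k=1,2$, and that $\sum\E^{-\lambda|n|}\le\E^\Lambda$. Then the mean of $|n|$ with the weights $\E^{-2\cH_k}$ is at most $5\Lambda/\lambda$. If $|\cH_1-\cH_2|\le\varepsilon(1+|n|)$, then
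\[
\Big|\log\sum\E^{-2\cH_1}-\log\sum\E^{-2\cH_2}\Big|\le2\varepsilon(1+5\Lambda/\lambda).
\]
\end{lemma}

\begin{proof}
The mean of $\E^{\lambda|n|}$ is at most $\E^{5\Lambda}$, so Jensen's inequality gives the first claim. It applies to all convex combinations of $\cH_1$ and $\cH_2$. Differentiation along them gives the second claim.
\end{proof}

\begin{lemma}\label{lem:lim}
Let $q_m$ be uniformly bounded potentials which converge locally uniformly to $q$. Suppose the spectral subspace of $L_{q_m}$ for $(-\infty,A)$ has an orthonormal basis of eigenfunctions $\psi_{m,i}$ with centers $y_{m,i}$, at most $C_A$ of them in any unit interval. Suppose that for $|x|\le m$ the integral of $\psi_{m,i}^2$ over the side of $x$ opposite to $y_{m,i}$ is at most $C_A\E^{-c_A|x-y_{m,i}|}$. Then, along a subsequence, the $\psi_{m,i}$ with bounded centers converge in $L^2$ to eigenfunctions of $L_q$. These obey the same estimate for all $x$, and their span contains the spectral subspace of $L_q$ for $(-\infty,A)$.
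\end{lemma}

\begin{proof}
The $\psi_{m,i}$ are bounded in $H^2$ and have uniformly small tails, which gives the convergence. Let $\varphi\in L^2$ have compact support, and let $f$ be continuous with compact support in $(-\infty,A)$. By strong resolvent convergence and dominated convergence we may pass to the limit in $\langle\varphi,f(L_{q_m})\varphi\rangle=\sum_if(E_{m,i})|\langle\varphi,\psi_{m,i}\rangle|^2$. This gives completeness.
\end{proof}

\begin{lemma}\label{lem:V}
For an admissible gas there is a limit-periodic potential $V$ with
\beq\label{V}
V(x+t)=R-2\partial_t^2\log Z_x(t),\qquad\|V^{(k)}\|_\infty\le C_kR^{1+k/2}.
\eeq
The spectrum of $L_V$ in $(-\infty,R)$ is pure point with the eigenvalues $E_i$. For the normalized eigenfunction $\psi_i$, the integral of $\psi_i^2$ over the side of $x$ opposite to $y_i$ equals $\mathbb P_x(n_i\ne0)$.
\end{lemma}

\begin{proof}
First keep only the solitons with $|y_i|\le m$. Then $h_i(x)=\kappa_ix+\beta_i+\sum_{j\ne i,\,y_j>x}g_{ij}$ with constants $\beta_i$. Put $\phi_i=\sqrt{2\kappa_i}\E^{-\kappa_ix-\beta_i}$ and $K_{ij}=\phi_i\phi_j/(\kappa_i+\kappa_j)$. Cauchy's determinant gives
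\[
\tau(x):=\det(1+K)=\sum_A\exp\Big(-2\sum_{i\in A}(\kappa_ix+\beta_i)-2\sum_{\{i,j\}\subset A}g_{ij}\Big),
\]
where $A$ runs over all sets of solitons. By Kay and Moses \cite{KM}, the potential $V_m=R-2(\log\tau)''$ has the essential spectrum $[R,\infty)$, the eigenvalues $E_i$, and the normalized eigenfunctions $(\psi_i)=(1+K)^{-1}\phi$. By Lundina's theorem (\cite{Lu}, see also \cite{M}, \cite{HMR}), every such potential with nonnegative spectrum satisfies the bounds in \eqref{V}.

Differentiating $(\log\tau)'=-\phi\cdot(1+K)^{-1}\phi$ with respect to $\beta_i$ and integrating in $x$ shows that $\int_x^\infty\psi_i^2$ is the relative weight in $\tau(x)$ of the sets containing $i$. Now write $1_A(i)=1_{y_i>x}+n_i$. Then, for $|x|\le m$, the function $\tau(x+t)$ is the exponential of an affine function of $t$ times the part of the sum $Z_x(t)$ with $n$ supported in $|y_i|\le m$.

By (A4) and \eqref{count} these partial sums converge, with all derivatives in $t$. Moreover, the probability of $n_i\ne0$ is at most $\exp(P^{O(1)}-|x-y_i|/(PQ))$, uniformly in $m$. Thus $V_m$ converges locally uniformly, and Lemma~\ref{lem:lim} gives the spectral statements.

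Finally let $x\in\Z$ and label the solitons by $(y-x,l)$. Then each term of $Z_x(t)$ is $2$-adically uniformly continuous in $x$, and the sum converges uniformly in $x$. Hence $\|V(\cdot+2^sk)-V\|_\infty\to0$ as $s\to\infty$, uniformly in $k\in\Z$. So $V$ is limit-periodic.
\end{proof}

\begin{lemma}\label{lem:base}
Let $J=[0,R-Q^{-2}]$ and $\Cp(S\cap J)\ge\E^{-P}$. Then the gas with $N=\delta^3\nu_J$ and $b_i=0$ is $(R,P)$-admissible.
\end{lemma}

\begin{proof}
(A1)--(A3) follow from Lemma~\ref{lem:nu}. By \eqref{LS} and \eqref{pert} we have $H(n)=\sum\kappa_i|n_i||x-y_i|+O(\delta^2\|n\|)$. Since at most one soliton lies within distance $1$ of $x$, this gives (A4).
\end{proof}

\section{Finite-gap backgrounds with narrow bands}\label{sec:bands}

Fix an $(R,P)$-admissible gas and a number $\tilde R$ with $R+1\le\tilde R\le P$. Let $\tk,\tilde g,\tilde U$ be defined as $\kappa,g,U$, with $\tilde R$ in place of $R$. In this section we replace the spectrum in $[R,\tilde R]$ by narrow bands.

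The function $\lambda=\kappa-U^N$ is nonnegative on $\R$ and vanishes on $[R,\infty)$. Its Riesz measure on $[R,\tilde R]$ is
\[
d\alpha(t)=\Big(1-\int\frac{2\kappa(s)}{t-s}dN(s)\Big)\frac{dt}{2\pi\sqrt{t-R}},
\]
and by \eqref{mass} the first factor lies in $[1/P,1]$. The maximum principle gives
\beq\label{lam}
\lambda=\tk-\tilde U^N-\tilde U^\alpha .
\eeq
Let $\eta=Q^2/T$. Let $\alpha_0$ be the measure on $[R,\tilde R]$ whose density is the minimum of the density of $\alpha$ and $\eta/(\tilde R-t)$, and let $\alpha_1=\alpha-\alpha_0$. Then $\alpha_1=0$ on $[\tilde R-\eta,\tilde R]$, and $\alpha_1\ge\alpha/2$ where $\tilde R-t\ge P^2\eta$.

Define the \emph{centers} $c_1<\dots<c_d$ as the smallest solutions of $\alpha_1([R,c_k])=k/T$, with $d$ maximal. Put $c_0=R$ and $c_{d+1}=\tilde R$. Then $d\le\sqrt PT/\pi$ and $\tilde R-c_d\ge\eta$, and for $0\le k\le d$,
\beq\label{spacing}
c_{k+1}-c_k\ge T^{-2},\qquad\sqrt{c_{k+1}-R}-\sqrt{c_k-R}\le h:=Q^{O(1)}/T .
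\eeq
An energy $E\in[0,\tilde R)$ is called \emph{regular} if its distance from all centers is at least $\delta$. Set
\[
\lambda_*(E)=\tk(E)-\tilde U^N(E)-\frac1T\sum_{k:\,|E-c_k|\ge\delta}\tilde g(E,c_k).
\]

\begin{lemma}\label{lem:lam}
Let $E\in[0,\tilde R)$ and $m(E)=\min\{1,\tk(E)/\sqrt\eta\}$. Then
\[
Q^{3/2}m(E)/T\le\lambda_*(E)-\lambda(E)\le C\eta .
\]
In particular $\lambda_*(E)\ge Q\tk(E)/T$.
\end{lemma}

\begin{proof}
In the variable $\tk=\tk(t)$, the measure $\alpha_0$ is at most $2\eta\,d\tk/\tk$, and it is at least $P^{-2}\eta\,d\tk/\tk$ for $\sqrt\eta\le\tk\le1$. Since $\tilde g$ depends only on the ratio of two values of $\tk$, \eqref{gest} gives
\[
P^{-O(1)}\eta\,m(E)\le\tilde U^{\alpha_0}(E)\le C\eta .
\]
The function $f=\min\{\tilde g(E,\cdot),\log(4P/\delta)\}$ is unimodal and at most $Pm(E)$ on $[R,\tilde R-\eta]$. Hence $\int fd\alpha_1$ and $T^{-1}\sum f(c_k)$ differ by at most $CPm(E)/T$. The truncation matters only if $E$ is within $\delta$ of $[R,\tilde R-\eta]$, in which case $m(E)\ge1/2$. It changes the integral by $O(\sqrt\delta)$, and leaving out a center changes the sum by at most $P/T$. By \eqref{lam} we obtain $\lambda_*-\lambda=\tilde U^{\alpha_0}+O(Pm/T)$, and the claim follows.
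\end{proof}

Put $D_k=T\lambda_*(c_k)$, so that $Q\le D_k\le CQ^2$. Let $\Sigma_k$ be the closed interval with midpoint $c_k$ and length $16\tk(c_k)^2\E^{-D_k}$, and let
\[
\Sigma=\Sigma_1\cup\dots\cup\Sigma_d\cup[\tilde R,\infty).
\]
Let $G$ be the Green function of $\C\setminus\Sigma$, let $v_k$ be the harmonic measure of $\Sigma_k$, and let $v=(v_1,\dots,v_d)$. We also need the Martin function and its masses,
\[
M(z)=\lim_{t\to-\infty}\tfrac12\sqrt{-t}\,G(z,t),\qquad\rho=\lim_{t\to-\infty}\tfrac12\sqrt{-t}\,v(t).
\]
Since $g\le G\le\tilde g$, we have $\kappa\le M\le\tk$. Define a positive matrix $B$ by
\[
(B^{-1})_{jk}=\frac1{2\pi}\int_\C\nabla v_j\cdot\nabla v_k ,
\]
and write $\langle\xi,\xi'\rangle=\xi\cdot B\xi'$ and $|\xi|_B^2=\langle\xi,\xi\rangle$. Let $e_k$ be the standard basis of $\R^d$, $\one=\sum e_k$, and $\bar v=\int v\,dN$. The symbol $\approx$ means equality up to an error $\E^{-Q}\delta^{-O(1)}$.

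\begin{lemma}\label{lem:B}
We have $1\le B\le T^{O(1)}$. For $j\ne k$ and regular $E\ne E'$,
\begin{gather*}
B_{kk}\approx D_k,\quad B_{jk}\approx\tilde g(c_j,c_k),\quad\langle e_k,v(E)\rangle\approx\tilde g(c_k,E),\quad\langle e_k,\rho\rangle\approx\tk(c_k),\\
\langle v(E),v(E')\rangle\approx\tilde g(E,E')-G(E,E'),\qquad\langle v(E),\rho\rangle\approx\tk(E)-M(E).
\end{gather*}
Moreover,
\beq\label{equil}
\rho\approx\bar v+\frac1T\one,\qquad M(E)-\int G(E,t)dN(t)\approx\lambda_*(E).
\eeq
\end{lemma}

\begin{proof}
Let $B^0$ have the diagonal entries $D_k$ and the other entries $\tilde g(c_j,c_k)$. The logarithmic potential of the arcsine measure $\chi_k$ of $\Sigma_k$ equals $\log(4/|\Sigma_k|)$ on $\Sigma_k$. By the choice of the lengths, $\tilde U^{\chi_k}\approx B^0_{jk}$ on $\Sigma_j$ for all $j,k$.

The $\tilde g$-energy matrix of the arcsine measures of the intervals $[c_k-\delta,c_k+\delta]$ is positive. Its diagonal entries are at most $P$, and its other entries are within $\delta T^{O(1)}$ of those of $B^0$. Hence $B^0\ge Q-P-1\ge2$.

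The function $v_j$ is the $\tilde g$-potential of a measure which has constant sign and mass $(B^{-1})_{kj}$ on $\Sigma_k$. Integrating $v_j$ against $\chi_k$ shows that $B^0B^{-1}$ is the identity, up to an error $\E^{-Q}\delta^{-O(1)}\|B^{-1}\|$. This gives $\|B^{-1}\|\le1$ and $B\approx B^0$.

Next, $G(z,E)=\tilde g(z,E)-\int\tilde g(z,t)d\omega_E(t)$, where $\omega_E$ is the harmonic measure at $E$ restricted to the bands. It has mass $v_k(E)$ on $\Sigma_k$. Integration against $\chi_k$ gives the formula for $\langle e_k,v(E)\rangle$, and $z=E'$ then gives the one for $\langle v(E),v(E')\rangle$. The formulas with $\rho$ follow in the same way, after multiplying by $\frac12\sqrt{-E}$ and letting $E\to-\infty$.

By the definition of $D_k$ we now have $\langle e_k,\rho-\bar v-T^{-1}\one\rangle\approx0$ for all $k$. This is the first part of \eqref{equil}, and pairing it with $v(E)$ gives the second.
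\end{proof}

\begin{lemma}\label{lem:small}
On $\C$ we have $0\le M-\kappa\le Q^{O(1)}/T$ and, for $t\in[0,R-Q^{-2}]$, also $0\le G(\cdot,t)-g(\cdot,t)\le Q^{O(1)}/T$.
\end{lemma}

\begin{proof}
Let $M_*$ be the maximum of $M$ on $[R,\tilde R]$. By the maximum principle, $M\le\kappa+M_*$. For $E\in[R,\tilde R]$ consider the disc with center $E$ and radius $10h(\sqrt{E-R}+h)$. On this disc $\kappa\le Ch$. By \eqref{spacing}, the concentric disc of half the radius contains a band. This band has length at least $\E^{-CQ^2}$, so its harmonic measure at $E$, relative to the larger disc, is at least $cQ^{-2}$. As $M$ is subharmonic and vanishes on the band,
\[
M(E)\le(1-cQ^{-2})(M_*+Ch).
\]
Hence $M_*\le CQ^2h$. The same argument applies to $G(\cdot,t)$, because $g(z,t)\le C\kappa(z)/\kappa(t)\le CQh$ on these discs.
\end{proof}

Now we introduce the theta function
\[
\theta(\zeta)=\sum_{m\in\Z^d}\exp\big(-|\zeta+m|_B^2\big),\qquad\zeta\in\R^d .
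\]
Since $1\le B\le T^{O(1)}$, the first part of Lemma~\ref{lem:comp}, with the size $|\zeta+m|^2$, shows that
\beq\label{crude}
|\log\theta|+|\nabla\log\theta|+|\nabla^2\log\theta|\le T^{O(1)}.
\eeq
The next lemma is the key estimate. Let $\mathcal X$ be the set of all vectors
\[
t_1\one+t_2\rho+t_3s+t_4s'+\int v\,d\beta .
\]
Here $|t_j|\le\delta^{-2}$, and $\beta$ is a signed measure on $[0,R-Q^{-2}]$ of total variation at most $\delta^{-2}$. Each of $s,s'$ is either some $e_k$ or a vector $v(E)$ with a regular $E\le\tilde R-\tilde Q^{-2}$.

\begin{lemma}\label{lem:flat}
There is $\zeta_0\in[0,1]^d$ such that, for all $\zeta\in\zeta_0+\mathcal X$ and all $t\in[0,R-Q^{-2}]$, the functions
\[
f_t(\zeta)=\log\theta(\zeta+\tfrac12v(t))-\log\theta(\zeta),\qquad f_\infty(\zeta)=\rho\cdot\nabla\log\theta(\zeta)
\]
are at most $T^{-1/15}$ in absolute value.
\end{lemma}

\begin{proof}
\emph{Step 1: a formula in terms of the Dirichlet divisor.} Consider the hyperelliptic surface obtained by gluing two copies of $\C\setminus\Sigma$ along $\Sigma$. Its points are $(z,\sigma)$ with $\sigma=\pm1$. The differentials $\partial v_k=\frac{\partial v_k}{\partial z}dz$ extend holomorphically to it. Their periods along the ovals over the $d$ bounded gaps generate $\Z^d$, and their periods around the bands are the columns of $\pm\I\pi B^{-1}$. By Poisson summation, $\theta$ is a constant multiple of the corresponding Riemann theta function. The Abel map $\mathcal A$ with base point $\infty$ satisfies $\mathcal A(t,+)=v(t)/2$ for $t<R$.

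We use the following classical facts (see \cite{BBEIM}, \cite{GH}, and \cite[Ch.~6]{F}). For real $\zeta$ the function $\theta(\zeta+\mathcal A(\cdot))$ has exactly $d$ zeros $(\mu_l,\sigma_l)$, one on each oval. The map from these divisors to $\zeta$ is a diffeomorphism from the product of the ovals onto $\R^d/\Z^d$, given by $\zeta=\text{const}-\sum_l\mathcal A(\mu_l,\sigma_l)$.

The expression
\[
\log\Big|\frac{\theta(\zeta+\mathcal A(z,\sigma))}{\theta(\zeta)}\Big|-\frac12\sum_l\big(\log|z-\mu_l|-\sigma\sigma_lG(z,\mu_l)\big)
\]
does not depend on $\zeta$. Indeed, the difference for two real values of $\zeta$ is single valued and harmonic on the whole surface, and it vanishes at $\infty$. Therefore, for $t<R$,
\[
f_t=\text{const}+\frac12\sum_l\big(\log(\mu_l-t)-\sigma_lG(t,\mu_l)\big),\qquad f_\infty=\text{const}-\sum_l\sigma_lM(\mu_l).
\]
The second formula follows from the first as $t\to-\infty$.

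Let $f$ be one of the functions in the lemma. It has mean zero on the torus. By \eqref{spacing} and Lemma~\ref{lem:small}, $f=\text{const}+\sum_l\varphi_l(\mu_l,\sigma_l)$, where each $\varphi_l$ has oscillation at most $\varepsilon:=Q^{O(1)}/T$.

\emph{Step 2: the normalized differentials.} Let $\omega_k=\partial(v_1+\dots+v_k)$, and orient the ovals so that $\oint_l\omega_k=\delta_{lk}$. Here the $l$-th gap is the one to the right of $\Sigma_l$. By Rolle's theorem $\omega_k$ has a zero in each gap $l\ne k$, and this accounts for all its zeros. So $\omega_l$ is a probability measure on the $l$-th oval. For $k\ne l$, the number $t_{lk}=\oint_l|\omega_k|$ is twice the maximum, over the $l$-th gap, of the harmonic measure of the part of $\Sigma$ beyond the $k$-th gap. In particular $t_{lk}\le2$.

Let $|k-l|>T^{2/3}$. An interval of length $r$ has $\alpha$-mass at most $\sqrt r/\pi$. So that part of $\Sigma$ has distance at least $r=T^{-2/3}$ from every point $\mu$ of the $l$-th gap. Since $M(z)\ge\kappa(z)\ge|\Im z|/(2\sqrt P)$ for $|z-\mu|\le r$, the function
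\[
r^{-2}\Re(z-\mu)^2+4\sqrt P\,r^{-1}M(z)
\]
is at least $1$ on the circle $|z-\mu|=r$. It is nonnegative on $\Sigma$ and harmonic off $\Sigma$. Thus it majorizes the harmonic measure in the disc, and $z=\mu$ gives $t_{lk}\le Q^{O(1)}T^{-1/3}$. Consequently
\beq\label{TV}
\sum_kt_{lk}^2\le CT^{2/3}.
\eeq

\emph{Step 3: concentration.} Normalize $\varphi_l$ by $\oint_l\varphi_l\omega_l=0$. In the divisor coordinates, Lebesgue measure on the torus is $\det(\omega_k(\mu_l,\sigma_l))$. Hence
\[
\int\exp\Big(\tau\sum_l\varphi_l\Big)d\zeta=\det(1+A),\qquad A_{lk}=\oint_l(\E^{\tau\varphi_l}-1)\omega_k .
\]
For real $\tau$ with $|\tau|\varepsilon\le1$ we have $A_{ll}\le\tau^2\varepsilon^2$ and $|A_{lk}|\le2|\tau|\varepsilon t_{lk}$. Every real matrix satisfies $\det(1+A)\le\exp(\tr A+\frac12\sum A_{lk}^2)$. So by \eqref{TV} the integral is at most
\[
\exp(C\tau^2\varepsilon^2dT^{2/3})\le\exp(\tau^2Q^{O(1)}T^{-1/3}).
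\]
In particular $\sum\varphi_l$ has mean zero, so it equals $f$. Taking $\tau=\pm T^{1/7}$, we see that $|f|\le T^{-1/14}$ outside a set of measure $C\exp(-T^{1/14})$.

\emph{Step 4: covering $\mathcal X$.} Each $v_k$ is harmonic and bounded by $1$ in the disc of radius $Q^{-2}$ around any point of $[0,R-Q^{-2}]$. On subintervals of length $Q^{-2}/4$ it is therefore approximated to within $\delta^4$ by polynomials of degree $O(\log(1/\delta))$. So the vectors $\int v\,d\beta$ lie within $\delta$ of a fixed subspace of dimension $Q^{O(1)}$. Also $|v'(E)|\le\delta^{-2}$ at the energies allowed for $s$ and $s'$. Hence $\mathcal X$ is covered by $\exp(Q^{O(1)})$ balls of radius $3\delta$.

Apply Step 3 to the translates of $f$ by the midpoints of these balls, for $f_\infty$ and for $f_t$ with $t$ in a $\delta$-net. The exceptional sets have total measure less than $1$. Choose $\zeta_0$ outside them. By \eqref{crude}, passing from the nets to all $\zeta$ and $t$ costs only $\delta T^{O(1)}$.
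\end{proof}

\section{Construction of the potential and estimates}\label{sec:step}

We keep the setting of Section~\ref{sec:bands} and assume in addition that
\beq\label{thick}
\Cp(S\cap[E-\delta^2,E+\delta^2])\ge\E^{-P},\qquad R\le E\le\tilde R .
\eeq
We will construct an $(\tilde R,\tilde P)$-admissible gas which contains the old solitons and has almost the same potential. Its quantities carry a tilde.

Let $K_k=[c_k-\delta^2,c_k+\delta^2]$. Let $J_0,\dots,J_d$ be the closures of the components of $[R-Q^{-2},\tilde R-\tilde Q^{-2}]\setminus\bigcup K_k$, from left to right. By \eqref{thick}, Lemma~\ref{lem:nu} applies to all these intervals. We choose the measures so that their distribution functions are also dyadic at the points $c_k\pm\delta$, and set
\[
\tilde N=N+\frac1T\sum_{k=1}^d\nu_{K_k}+w\sum_{k=0}^d\nu_{J_k},\qquad w=\tilde\delta^3 .
\]
The old solitons keep their energies, and we denote their set by $O$. A new soliton is a \emph{core soliton} if its energy lies in some $K_k$, and \emph{sparse} otherwise. The solitons with $|E_i-c_k|<\delta$ form the \emph{band} $\mathcal B_k$. The remaining new solitons form the set $X$; they are sparse and have regular energies. All these sets are periodic in $y$, and at most $P$ solitons share a position.

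The members of one band have distinct positions. Neighbors in a band are at most $2T$ apart, because the $u$-interval of $K_k$ contains a dyadic interval of length $1/(2T)$. We also claim that
\beq\label{far}
\text{distinct sparse solitons are at least $\delta^{-3}$ apart.}
\eeq
Indeed, if $E_i\in J_k$, then $u_i$ is a multiple of $\delta^3$ plus a remainder in $(kw,(k+1)w)\subset(0,\delta^7)$. So the digits of $y_i$ with weights in $[\delta^{-3},\delta^{-7})$ are the same for all sparse solitons. If two of them are less than $\delta^{-3}$ apart, their higher digits agree as well. Then they have the same remainder, hence the same $k$ and the same $u_i$, and they coincide.

Put $s_i=e_k$ for $i\in\mathcal B_k$ and $s_i=v(E_i)$ for $i\in O\cup X$. Thus $|s_i|\le1$. We write $s(n)=\sum n_is_i$ and define
\[
\zeta(x)=\zeta_0+\frac xT\one-\sum_{i\text{ core}}\big(1_{y_i\le x}-1_{y_i\le0}\big)s_i+\delta\int_0^{1/\delta}\Big(\sum_{\substack{i\text{ not core}\\x<y_i\le x+t}}s_i-t\bar v\Big)dt .
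\]
The second and third terms together have period $1/w$, and the last term depends on finitely many solitons. So $\zeta$ is limit-periodic on $\Z$. From \eqref{disc}, \eqref{equil}, and \eqref{far} we get
\beq\label{zeta}
|\zeta(x)|\le T^{O(1)},\qquad d\zeta=\big(\rho+O(\delta T^{O(1)})\big)dx-\sum_is_i\,\delta_{y_i},
\eeq
where $\delta_y$ is the unit mass at $y$. Let $b_i^0=b_i$ for $i\in O$ and $b^0_i=0$ otherwise. The new gas is completed by the limit-periodic numbers
\[
\tilde b_i=b_i^0+\langle\zeta(y_i),s_i\rangle+\tfrac12|s_i|_B^2 .
\]

To describe $\tilde H$ we introduce model data. Let $\kappa_i^0=M(E_i)$ on $O\cup X$, and $\kappa_i^0=0$ on the bands. Call a pair \emph{exceptional} if it consists of an edge soliton of the old gas and a member of $X$ with energy in $J_0$. Let
\[
g_{ij}^0=\begin{cases}G(E_i,E_j)&\text{for pairs in $O\cup X$ which meet $O$ and are not exceptional},\\ \tilde g_{ij}-D_k&\text{for }i,j\in\mathcal B_k,\\0&\text{otherwise}.\end{cases}
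\]
Let $H^0$ be formed from $\kappa^0,g^0,b^0$ as in \eqref{h} and \eqref{H}.

\begin{lemma}\label{lem:square}
With $\zeta=\zeta(x)$,
\begin{align*}
\tilde H(n)&=H^0(n)+\tfrac12|\zeta+s(n)|_B^2-\tfrac12|\zeta|_B^2+O(\delta^{1/2}\|n\|),\\
\tk\cdot n&=\kappa^0\cdot n+\langle\rho,s(n)\rangle+O(\delta^{1/2}\|n\|).
\end{align*}
\end{lemma}

\begin{proof}
Put $\hat\kappa_i=\tk_i-\langle\rho,s_i\rangle$, $\hat g_{ij}=\tilde g_{ij}-\langle s_i,s_j\rangle$, and
\[
\hat h_i(x)=\tilde h_i(x)-\langle\zeta(x),s_i\rangle-\tfrac12\epsilon_i|s_i|_B^2 .
\]
Since $n_i^2=\epsilon_in_i$, we have exactly
\[
\tilde H(n)=\sum n_i\hat h_i(x)+\sum_{\{i,j\}}n_in_j\hat g_{ij}+\tfrac12|\zeta+s(n)|_B^2-\tfrac12|\zeta|_B^2 .
\]
Moreover $\hat h_i(y_i)=b_i^0$. By \eqref{zeta}, $\hat h_i$ has the slope $\hat\kappa_i+O(\delta T^{O(1)})$ and jumps by $-\hat g_{ij}$ at $y_j$ for $j\ne i$; the jump of $\epsilon_i$ cancels the term $j=i$. By Lemma~\ref{lem:B}, $|\hat\kappa_i-\kappa_i^0|\le\delta T^{O(1)}$. In view of \eqref{pert}, it remains to show that $\Delta_{ij}=|\hat g_{ij}-g_{ij}^0|$ satisfies
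\[
\sum_{j\ne i,\ |y_j-y_i|\le\ell}\Delta_{ij}\le\delta^{1/2}(1+\ell).
\]
There are three kinds of pairs.

For an exceptional pair, $\Delta_{ij}\le\tilde g_{ij}+\delta$. Apply \eqref{LS} to $J=(R-1/P,c_1-\delta^2]$. By (A3) and \eqref{nu}, the terms $\tilde g_{ij}$ sum to at most $C(\delta^2+Pw)(1+\ell)$.

For two sparse solitons which are not in the same band, $\Delta_{ij}\le\tilde g_{ij}+T^{O(1)}$. If their energies lie in different intervals $J_k$, then $\tilde g_{ij}\le P$. So by \eqref{far}, and by \eqref{LS} within each $J_k$, the sum is at most $(\delta^3T^{O(1)}+CPw)(1+\ell)$.

For all other pairs, $\Delta_{ij}\le\delta T^{O(1)}$ by Lemma~\ref{lem:B}. Here, unless both lie in the same band, we replace the energy of a band member in $\tilde g_{ij}$ by its center. This moves the energy by at most $\delta$, while the other energy is at distance at least $T^{-2}/2$. The only exception is a core soliton paired with a member of $X$, and then the energy moves by at most $\delta^2$ and the distance is at least $\delta/2$.
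\end{proof}

We write $n_O$ and $n_X$ for the restrictions of $n$, and $m_k=\sum_{i\in\mathcal B_k}n_i$. Call $i$ \emph{occupied} if $1_{y_i>x}+n_i=1$, and \emph{empty} otherwise. An \emph{inversion} in $\mathcal B_k$ is a pair with $y_i<y_j$ such that $i$ is occupied and $j$ is empty. Let $I_k$ be the number of inversions. Let $r_i$ be the number of members of the band which lie on the same side of $x$ as $i$, but closer to $x$. We recall the usual correspondence with partitions. For given $m_k$, the number of configurations of $\mathcal B_k$ with $I_k=I$ is the number of partitions of $I$, and
\beq\label{frob}
\sum_{i\in\mathcal B_k}|n_i|(r_i+\tfrac12)=I_k+\tfrac12m_k^2 .
\eeq

\begin{lemma}\label{lem:split}
We have $H^0(n)=H(n_O)+H^X(n_X)+\sum_kH^k+\mathcal R(n_O,n_X)$, where $H$ belongs to the old gas and
\begin{gather*}
H^X(n_X)\ge\|n_X\|_\tk/T-Q^{O(1)},\qquad H^X(0)=0,\\
|\mathcal R|\le P^{O(1)}Q^{-1}(1+\|n_O\|_\kappa)+\delta\|n_X\| .
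\end{gather*}
The term $H^k$ depends only on the configuration of $\mathcal B_k$. It satisfies $H^k\ge QI_k/2$, and it vanishes if $I_k=0$.
\end{lemma}

\begin{proof}
The bands do not interact with each other, or with $O\cup X$, in $H^0$. Expanding \eqref{h} and \eqref{H} gives
\[
H^k=\sum_{\text{inversions}}(D_k-\tilde g_{ij}).
\]
This depends only on the set of occupied solitons. So we may describe that set from a point $x$ for which $m_k=0$. Then every inversion has a member $i$ with $n_i\ne0$ such that the other member is at most $2r_i+1$ places away in the band. By \eqref{LS} and \eqref{nu}, these $\tilde g_{ij}$ sum to at most $CP(r_i+1)$ for each $i$. Now \eqref{frob} gives $H^k\ge(D_k-CP)I_k$.

Next let
\[
H^X(n_X)=\sum_{i\in X}n_i\Big(M(E_i)(x-y_i)-\sum_{j\in O}g^0_{ij}\big(1_{y_j\le x}-1_{y_j\le y_i}\big)\Big).
\]
For $i\in X$ and $j\in O$, Lemma~\ref{lem:small} and \eqref{gest} give
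\beq\label{cross}
0\le g_{ij}^0\le P^{O(1)}/Q,\qquad M(E_i)\le2/Q .
\eeq
Indeed, either $E_i\ge R$, or $\kappa(E_i)\le1/Q$ and $g^0_{ij}\neq0$ requires $\kappa(E_j)\ge P^{-1/2}$. By Harnack's inequality, $g^0_{ij}$ has variation $Q^{O(1)}$ as a function of $E_j$. So by \eqref{disc}, \eqref{equil}, and Lemma~\ref{lem:lam}, the term of $H^X$ with $n_i\ne0$ is at least
\[
\tfrac12Q\tk_i|x-y_i|/T-Q^{O(1)}\log(2+|x-y_i|).
\]
Since $\tk_i\ge1/\tilde Q$, the logarithm is absorbed if $|x-y_i|\ge1/\delta$. By \eqref{far} at most one $i\in X$ is closer to $x$. This proves the bound on $H^X$.

The remainder $\mathcal R$ has two parts. The first comes from replacing $\kappa,g$ by $M,G$ on $O$. By Lemma~\ref{lem:small} and \eqref{pert} it is at most $Q^{O(1)}T^{-1}\|n_O\|$. The second comes from the action of $X$ on $O$. By \eqref{far} and \eqref{cross} it is at most
\[
P^{O(1)}Q^{-1}\big(\#n_O+\delta^3\|n_O\|+\#n_O\,\#n_X\big).
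\]
Now use $\|n_O\|\le Q\|n_O\|_\kappa$, \eqref{count}, and the consequence
\beq\label{nX}
(\#n_X)^2\le C(1+\delta^3\|n_X\|)
\eeq
of \eqref{far}.
\end{proof}

\begin{lemma}\label{lem:adm}
The new gas is $(\tilde R,\tilde P)$-admissible.
\end{lemma}

\begin{proof}
(A1) holds because $S$ has no isolated points. The only part of $\tilde N$ above $\tilde R-1/\tilde P$ comes from $w\nu_{J_d}$, so (A3) follows from \eqref{nu}.

Let $E\in\supp\tilde N$. If $E$ is regular, then $\tk(E)-\tilde U^{\tilde N}(E)=\lambda_*(E)+O(\delta^{1/2})$. If not, the nearest center contributes a further error of at most $3P/T$, and $m(E)\ge1/2$. In both cases Lemma~\ref{lem:lam} gives $\tk(E)-\tilde U^{\tilde N}(E)\ge\tk(E)/T$. This proves (A2).

For (A4) put
\[
\mathcal E=\|n_O\|_\kappa+\|n_X\|_\tk+\sum_kI_k+|\zeta+s(n)|^2 .
\]
Lemmas~\ref{lem:square} and \ref{lem:split}, the old (A4), and $B\ge1$ give
\[
\tilde H(n)\ge\mathcal E/(2T)-T^{O(1)}-C\delta^{1/2}\|n\| .
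\]
By \eqref{frob}, the bands contribute at most $CT(\sum I_k+|m|^2)$ to $\|n\|$, where $m=(m_k)$. Moreover $|m|\le|\zeta+s(n)|+|\zeta|+\#n_O+\#n_X$. With \eqref{count} and \eqref{nX} we obtain $\|n\|_\tk\le T^{O(1)}(1+\mathcal E)$. As $\|n\|\le\tilde Q\|n\|_\tk$, it follows that $\tilde H(n)\ge T^{-O(1)}\|n\|_\tk-T^{O(1)}$, which implies (A4).
\end{proof}

\begin{lemma}\label{lem:close}
The potentials of the two gases satisfy $\|\tilde V-V\|_\infty\le1/P$. If $F$ is a function of $n_O$ with $0\le F\le\Phi$, then
\beq\label{Fcomp}
\log\tilde{\mathbb E}_x\E^{2F}\le\log\mathbb E_x\E^{2F}+(1+\Phi)/P .
\eeq
\end{lemma}

\begin{proof}
Let $Z_x(t;F)$ and $\tilde Z_x(t;F)$ be the sums \eqref{H} with the extra factor $\E^{2F}$. We claim that, for $|t|\le1$,
\beq\label{claim}
\log\tilde Z_x(t;F)=\log Z_x(t;F)+|\zeta+t\rho|_B^2+C_x+O\big((1+\Phi)Q^{-1/2}\big),
\eeq
where $C_x$ depends on neither $t$ nor $F$.

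By Lemma~\ref{lem:square}, $\tilde H(n)+t\tk\cdot n$ differs by $O(\delta^{1/2}\tilde Q\|n\|_\tk)$ from
\[
H^0(n)+t\kappa^0\cdot n+\tfrac12|\zeta+t\rho+s(n)|_B^2-\tfrac12|\zeta+t\rho|_B^2 .
\]
Use \eqref{count} and \eqref{tilt} for the new gas, and Lemma~\ref{lem:comp} with $\Lambda=\tilde P^{O(1)}+\Phi$. They show that this replacement changes $\log\tilde Z_x(t;F)$ by at most $\delta^{1/2}\tilde Q^{O(1)}(1+\Phi)$.

Now we sum over the bands. For given $m_k$, the sum of $\E^{-2H^k}$ lies between $1$ and $1+\E^{-Q/2}$, by Lemma~\ref{lem:split}. The sum over $m\in\Z^d$ then produces $\theta$. Up to a factor $1+O(d\E^{-Q/2})$, and after dividing by $\exp|\zeta+t\rho|_B^2$, we are left with
\beq\label{left}
\sum_{n_O,n_X}\E^{-2(H(n_O)+H^X(n_X)+\mathcal R+t\kappa^0\cdot n-F)}\,\theta\big(\zeta+t\rho+s(n_O)+s(n_X)\big).
\eeq

Let $i_0$ be a member of $X$ nearest to $x$. Suppose first that $\|n_O\|+\|n_X\|\le1/\delta$. Then $n_X$ is supported on $i_0$, by \eqref{far}. We join $\zeta+n_{i_0}s_{i_0}$ to the argument of $\theta$ in \eqref{left} by a segment in the direction $\rho$ and by $2\#n_O$ steps $\pm\frac12v(E_i)$. At most one sparse soliton enters the integral in the definition of $\zeta$, so all these points lie in $\zeta_0+\mathcal X+\Z^d$. Hence Lemma~\ref{lem:flat} applies to each step. If instead $\|n_O\|+\|n_X\|>1/\delta$, we use \eqref{crude}. In both cases the logarithm of the theta factor equals
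\[
\log\theta(\zeta+n_{i_0}s_{i_0})+O\big(T^{-1/15}(1+\#n_O)+\delta^{1/2}(\|n_O\|+\|n_X\|)\big).
\]
By Lemma~\ref{lem:small} and \eqref{cross}, $\kappa^0\cdot n=\kappa\cdot n_O+O(Q^{-1}(\#n_O+\#n_X))$. Together with the bound on $\mathcal R$, this shows that the general term of \eqref{left} is
\[
\E^{-2(H(n_O)+t\kappa\cdot n_O-F)}\cdot\E^{-2H^X(n_X)}\theta(\zeta+n_{i_0}s_{i_0})\cdot\E^{O(Q^{-2/3}(1+\|n_O\|_\kappa)+\delta^{1/2}\|n_X\|)} .
\]
If we insert the upper or the lower bound for the last exponent, the sum factorizes. We apply Lemma~\ref{lem:comp} to each factor. By \eqref{count} and \eqref{tilt}, the logarithm of the sum over $n_O$ is within $Q^{-2/3}P^{O(1)}(1+\Phi)$ of $\log Z_x(t;F)$. By Lemma~\ref{lem:split}, \eqref{far}, and \eqref{crude}, the logarithm of the sum over $n_X$ is within $\delta^{1/2}\tilde Q^{O(1)}$ of
\[
C_x:=\log\sum_{n_X}\E^{-2H^X(n_X)}\theta(\zeta+n_{i_0}s_{i_0}).
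\]
This proves \eqref{claim}. Subtracting the case $F=0$ at $t=0$ gives \eqref{Fcomp}.

Finally let $f(t)=\log\tilde Z_x(t)-\log Z_x(t)-|\zeta+t\rho|_B^2$. By \eqref{V},
\[
2f''(t)=V(x+t)-\tilde V(x+t)+C_*,\qquad C_*=\tilde R-R-4|\rho|_B^2,
\]
and $|f'''|\le CP^{3/2}$. By \eqref{claim}, $f=C_x+O(Q^{-1/2})$ on $[-1,1]$. A second difference with step $P^{-3}$ gives $|f''(0)|\le1/(4P)$. So $\|V-\tilde V+C_*\|_\infty\le1/(2P)$. The spectra of $L_V$ and $L_{\tilde V}$ both begin at $0$, and hence $|C_*|\le1/(2P)$.
\end{proof}

It remains to iterate the construction.

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{lem:nec} only (b)$\Rightarrow$(c) is left. Hypothesis~\ref{Hyp} implies \eqref{weak} for every translate of $S$, so we may assume $\min S=0$.

Let $R^*(P)$ be the infimum of all $R\ge2$ such that $\Cp(S\cap[E-\delta^2,E+\delta^2])\ge\E^{-E}$ for all $E\ge R$. This function is nondecreasing. As $\delta^2=P^{-2a^5}$, condition \eqref{weak} gives $R^*(P)\le P^{2a^5/k}$ for every $k$ and all large $P$. Choose a large power of two $P_0$ and put
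\[
P_{r+1}=P_r^{a^3},\qquad R_r=R^*(P_r)+\log_2P_r .
\]
Then $R_r\to\infty$, $R_r+1\le R_{r+1}\le P_r$, and $R_{r+1}=P_r^{o(1)}$ as $r\to\infty$. Moreover \eqref{thick} holds for $(R,\tilde R,P)=(R_r,R_{r+1},P_r)$. Lemmas~\ref{lem:base} and \ref{lem:adm} provide $(R_r,P_r)$-admissible gases, each containing the solitons of the preceding one. Let $V_r$ be their potentials.

By Lemma~\ref{lem:close}, \eqref{V}, and the Landau--Kolmogorov inequality,
\[
\|(V_{r+1}-V_r)^{(m)}\|_\infty\le C_mP_r^{-1/2}R_{r+1}^{(m+1)/2}.
\]
This is summable for every $m$. Hence $V_r$ converges in $C_b^\infty$ to a limit-periodic potential $p$.

Fix $A$ and choose $r_0$ with $R_{r_0}>A+1$. For all $r\ge r_0$, the eigenvalues of $L_{V_r}$ below $A$ are the energies of the same solitons, and they are dense in $S\cap(-\infty,A)$. For such a soliton $i$ let
\[
F=c_A|x-y_i||n_i|,\qquad c_A=(4P_{r_0}^{a+1})^{-1}.
\]
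By (A4) and \eqref{count}, for the gas $r_0$ the expectation $\mathbb E_x\E^{2F}$ is bounded uniformly in $x$ and $i$. Since $\sum1/P_r\le1$, repeated use of \eqref{Fcomp} gives $\mathbb E_x\E^{2F}\le C_A\E^{c_A|x-y_i|}$ for all later gases. Therefore
\[
\mathbb P_x(n_i\ne0)\le C_A\E^{-c_A|x-y_i|},
\]
uniformly in $r\ge r_0$. By Lemmas~\ref{lem:V} and \ref{lem:lim}, the spectrum of $L_p$ below $A$ is pure point, with these eigenvalues and with uniformly localized eigenfunctions. As $A$ is arbitrary, $L_p$ is uniformly localized and $\sigma(L_p)=S$.

Every $q$ in the hull is a uniform limit of translates of $p$. So $\sigma(L_q)=S$, and Lemma~\ref{lem:lim}, applied to these translates, shows that $L_q$ is uniformly localized.
\end{proof}

\end{document}
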